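# KAM tori for fully nonlinear wave equations, and quasi-periodic sound waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a KAM theorem for autonomous quasi-linear and fully nonlinear wave equations on an interval with fixed ends. Let $f(x,u,\partial u,\partial^2u)$ be any analytic nonlinearity that is reversible or Lagrangian. For almost every mass $m$, the equation $u_{tt}-u_{xx}+mu=f$ has analytic, linearly stable quasi-periodic solutions near any finite set of normal modes. Their amplitudes have density one at the origin. No parity or twist condition is required. The same theorem gives shock-free quasi-periodic solutions of the one-dimensional compressible Euler equations.

## 1. Introduction

### 1.1 Results

Let $I=[0,\pi]$. We study

$$u_{tt}-u_{xx}+V(x;\mu)u=f(x,u,u_t,u_x,u_{tt},u_{tx},u_{xx};\mu),\qquad u(t,0)=u(t,\pi)=0.\tag{1}$$

The parameter $\mu$ lies in a connected open subset $\mathcal M$ of a Euclidean space. The functions $V$ and $f$ are real analytic near $I\times\mathcal M$ and $I\times\{0\}\times\mathcal M$, and $f$ is at least quadratic in $u$ and its derivatives. We assume that the Dirichlet eigenvalues $\lambda_1^2<\lambda_2^2<\cdots$ of $-\partial_x^2+V$ are positive. The normalized eigenfunctions are $\phi_j$, with $\phi_j'(0)>0$.

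Since damping destroys quasi-periodic motion, some structure is needed. We assume one of the following.

* **(R)** *Reversible:* $f$ is unchanged when $(u_t,u_{tx})$ is replaced by $(-u_t,-u_{tx})$.
* **(L)** *Lagrangian:* $f=F_u-\partial_t(F_{u_t})-\partial_x(F_{u_x})$ for an analytic, at least cubic $F(x,u,u_t,u_x;\mu)$.

Every $f(x,u,u_x,u_{xx})$ satisfies (R).

Fix $\mu$ and a finite nonempty set $S\subset\mathbb N=\{1,2,\dots\}$. Call $\mathbf a\in(0,\infty)^S$ a *persistent amplitude* if there are a Diophantine vector $\omega\in\mathbb R^S$ and a real analytic $U:\mathbb T^S\times I\to\mathbb R$ with the following properties.

**(a)** $U(\theta+\omega t,x)$ solves (1) for every $\theta$.

**(b)** For $j\in S$, the coefficient of $e^{i\theta_j}\phi_j$ in $U$ is $\mathbf a_j/2$, and $|\omega_j-\lambda_j|\le|\mathbf a|^{1/3}$. Moreover,
$$\Big\|U-\sum_{j\in S}\mathbf a_j\cos\theta_j\,\phi_j\Big\|_{C^2}\le|\mathbf a|^{4/3}.$$

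**(c)** These solutions are linearly stable. Put $\|\psi\|_{\rm en}=\|\psi\|_{H^1}+\|\psi_t\|_{L^2}$. Every finite-energy solution of the linearized problem satisfies
$$\|\psi(t)\|_{\rm en}\le C(1+|t|)\|\psi(0)\|_{\rm en},$$
and the factor $1+|t|$ can be dropped on a subspace of codimension $|S|$.

The linear growth in (c) comes only from the dependence of $\omega$ on the amplitude. The proof also reduces the linearized equation to constant coefficients.

**Theorem 1.** *Assume (R) or (L). Assume that $1,\lambda_1,\lambda_2,\dots$ are linearly independent over $\mathbb R$ as functions on $\mathcal M$. Then for almost every $\mu$ and every finite nonempty $S\subset\mathbb N$, the persistent amplitudes contain a Borel set $\mathcal G$ with*
$$\lim_{\varepsilon\to0}\varepsilon^{-|S|}\operatorname{meas}\big(\mathcal G\cap(0,\varepsilon]^S\big)=1 .$$

**Corollary 2 (Klein–Gordon).** *Let $V_0(x)$ be analytic and let $f$ satisfy (R) or (L). The conclusion of Theorem 1 holds for*
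$$u_{tt}-u_{xx}+(V_0(x)+m)u=f$$
*for almost every $m$ such that $-\partial_x^2+V_0+m>0$.*

Next consider a polytropic gas between rigid walls at $X=0$ and $X=1$. At rest it has constant pressure $p_0$ and density $\varrho_0(X)$. If the particle at $X$ moves to $X+w(t,X)$, its pressure becomes $p_0(1+w_X)^{-\gamma}$. For smooth flows, the full Euler system is therefore equivalent to

$$w_{tt}=c_0(X)^2\,\Sigma(w_X)\,w_{XX},\qquad w(t,0)=w(t,1)=0,\tag{2}$$

with $c_0^2=\gamma p_0/\varrho_0$ and $\Sigma(y)=(1+y)^{-\gamma-1}$. Prescribing $c_0$ amounts to prescribing the entropy profile. Other choices of $\Sigma$ describe inhomogeneous nonlinear strings.

**Corollary 3 (sound waves).** *Let $\Sigma$ be analytic with $\Sigma(0)=1$. Let $\mathcal V$ be any finite-dimensional space of analytic functions on $[0,1]$ containing $1$ and $X$. For almost every positive $c_0\in\mathcal V$, the conclusion of Theorem 1 holds for (2), in the variables of Section 8. In particular, (2) has analytic, linearly stable quasi-periodic solutions with any number of independent frequencies.*

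The exceptional sets cannot be removed. For $V_0=m=0$ and $f=u_xu_{xx}$, and for a gas with constant $c_0$, every small nonzero solution forms a shock [19]. Our exceptional sets depend on the nonlinearity and are not explicit.

Suppose (1) is the restriction of an analytic equation on the circle that is invariant under $u(t,x)\mapsto-u(t,-x)$. Then the odd extensions of our solutions are analytic solutions on the circle, by uniqueness for the analytic Cauchy problem at $x=0$ and $x=\pi$.

### 1.2 Previous results

KAM theory for semilinear wave equations goes back to Kuksin [18], Wayne [27] and Pöschel [23]. Bourgain [8] and Chierchia–You [10] treated periodic boundary conditions, and Bambusi–Berti–Magistrelli [5] used the mass as the only parameter. Berti–Biasco–Procesi [6] allowed one derivative in the nonlinearity.

Quasi-linear KAM theorems are known for dispersive equations such as KdV [4] and water waves [3]. They are also known for equations with a single characteristic family [1, 15].

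For wave equations with two derivatives in the nonlinearity, much less was known:

* Rabinowitz [24] found periodic solutions in the presence of forcing and damping.
* Baldi [2] and Montalto [21] treated the forced Kirchhoff equation, whose wave speed does not depend on $x$.
* Delort [11] proved long-time existence for Hamiltonian quasi-linear Klein–Gordon equations.
* Berti–Feola–Procesi–Terracina [7] proved reducibility of the *linear* Klein–Gordon equation on the circle, under a quasi-periodic, parity-preserving, reversible perturbation of order two. Their motivation is the nonlinear problem, for which they note that no KAM theorem was available.
* Temple and Young [26] give time-periodic "pure tones" for the Euler equations with generic entropy profiles. They ask whether quasi-periodic mixed modes also persist.

To my knowledge, Theorem 1 is the first KAM theorem for wave equations with general quasi-linear or fully nonlinear terms. Corollary 3 answers the question of [26] affirmatively for almost every analytic profile, in the sense stated.

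### 1.3 Method

A second-order hyperbolic operator in two variables has, up to a factor, constant principal part in characteristic coordinates. Lewy [20] used this for the local Cauchy problem. We construct such coordinates globally and quasi-periodically. Because we change time as well as space, both characteristic families are straightened at once and the operator stays differential. This replaces the pseudo-differential Egorov analysis of [7].

We invert the transformed operator only in the energy space. We then recover analyticity in $x$ by solving the equation sideways, with $x$ as the evolution variable. For this reason no parity or compatibility conditions arise at the boundary. A single Newton scheme improves the solution, the coordinates and the reducing transformation together.

Several ingredients are adapted from earlier work:

* counterterms [22] and the straightening of vector fields on tori [14];
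* changes of variables inside a Newton scheme [4, 17];
* determinant nonresonance conditions [12, 28];
* asymptotically Töplitz matrices [6, 13];
* Rüssmann's nondegeneracy condition [5, 25].

We quote without proof only classical facts: Sturm–Liouville asymptotics, analytic perturbation theory [16], hyperbolic energy estimates, and the one-dimensional sublevel estimate.

## 2. Setting

Fix $S$, a closed cube $\mathcal M_0\subset\mathcal M$ and $\xi_*\in(0,1)$. Put $\nu=|S|$. Our parameters are
$$p=(\mu,\xi)\in\mathcal P=\mathcal M_0\times[\xi_*,1]^S .$$
We also let $p$ range over a small fixed convex complex neighbourhood $\mathcal P_{\mathbb C}$ of $\mathcal P$. Constants may depend on $V,f,S,\mathcal P$. They never depend on $p$, on the iteration step, or on the small number $\varepsilon$ below. We put $\eta=\varepsilon^{1/2}$ and $\langle j\rangle=1+|j|$.

**Spectral facts.** For $\mu\in\mathcal M_0$ the eigenvalues are simple, with gaps bounded below. Hence all $\lambda_j,\phi_j$ extend holomorphically to $\mathcal P_{\mathbb C}$, with $\int\phi_j\phi_k=\delta_{jk}$. Let $\mathsf s_j=\sqrt{2/\pi}\sin jx$ and $\mathsf c_j=\sqrt{2/\pi}\cos jx$. Uniformly on $I\times\mathcal P_{\mathbb C}$,

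$$\lambda_j=j+O(1/j),\qquad\phi_j=\mathsf s_j+O(1/j),\qquad\phi_j'/\lambda_j=\mathsf c_j+O(1/j).\tag{3}$$

Thus $(\phi_j)$ and $(\phi_j'/\lambda_j)$ are Bessel sequences. The expansion $g=\sum(\int g\phi_j)\phi_j$ extends to complex $\mu$ by analytic continuation, and identifies $L^2(I)$ with $\ell^2(\mathbb N)$ with uniformly equivalent norms. Define $D\phi_j=\lambda_j\phi_j$. Then $D^{-1}:L^2\to H^1_0$ and $D^{-2}:L^2\to H^2\cap H_0^1$ are bounded.

**Counterterms.** Replace $u$ by $\varepsilon u$ and divide (1) by $\varepsilon$. The new nonlinearity, still called $f$, is $O(\varepsilon)$ with its derivatives on bounded sets. Write $\partial_\omega=\omega\cdot\partial_\theta$. For $\omega,\zeta\in\mathbb C^S$ put

$$\mathcal F(u,\omega,\zeta)=\partial_\omega^2u-u_{xx}+Vu-f(x,u,\partial_\omega u,u_x,\partial_\omega^2u,\partial_\omega u_x,u_{xx})-\sum_{j\in S}\zeta_j\sin\theta_j\,\phi_j .$$

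We solve $\mathcal F=0$ near
$$u^0=\sum_{j\in S}\xi_j\cos\theta_j\,\phi_j,\qquad\omega^0=(\lambda_j)_{j\in S},\qquad\zeta=0,$$
and then show that $\zeta$ vanishes.

**Domains.** Let $K=2\sup_{\mathcal P_{\mathbb C}}|\omega^0|_\infty$ and
$$\Omega_\rho=\{(\theta,x)\in(\mathbb C/2\pi\mathbb Z)^S\times\mathbb C:\ |\operatorname{Im}\theta|_\infty+K\operatorname{dist}(x,I)<\rho\}.$$
The lift of $\Omega_\rho$ to $\mathbb C^{\nu+1}$ is convex. Fix $\rho_0\le1$ so that $V$, $f$ and the $\phi_j$ with $j\in S$ are holomorphic and bounded for $K\operatorname{dist}(x,I)<2\rho_0$.

For a Fourier series $w=\sum w_\ell e^{i\ell\cdot\theta}$ with values in a Banach space $X$, put
$$\|w\|_{\rho,X}=\sum_\ell e^{\rho|\ell|}\|w_\ell\|_X,\qquad|\ell|=\sum_j|\ell_j|.$$
We omit $X$ when it is clear. Let $\Pi_N$ be the truncation to $|\ell|\le N$, and $\Pi_N^\perp=\mathrm{Id}-\Pi_N$. Then

$$\|g\|_{\rho-\delta,C^2(I)}\le C\delta^{-\nu-2}\sup_{\Omega_\rho}|g|,\qquad\|\Pi_N^\perp w\|_{\rho-\delta}\le e^{-\delta N}\|w\|_\rho.\tag{4}$$

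## 3. Characteristic coordinates

Let $u,\beta_+,\beta_-$ be holomorphic on an open set $\mathcal U\subset\Omega_{\rho_0}$, and let $c\in\mathbb C$. Put
$$\alpha=\frac{\beta_--\beta_+}{2c},\qquad\beta=\frac{\beta_++\beta_-}2,\qquad\Psi(\theta,x)=(\theta+\omega\alpha,\ x+\beta).$$
In Sections 3 and 4 we assume:

* **(G1)** $u$ and $\beta$ vanish at $x=0$ and $x=\pi$.
* **(G2)** $\Psi$ maps $\mathcal U$ biholomorphically onto $\Omega_\rho$, where $\rho_0/2\le\rho\le\rho_0$.
* **(G3)** $|\omega-\omega^0|$, $|c-1|$, $\|u-u^0\|_{C^2(\mathcal U)}$ and $\|\beta_\pm\|_{C^2(\mathcal U)}$ are at most $\eta$.

Then $\Psi$ preserves the boundary values $x=0$ and $x=\pi$. Cauchy estimates transfer from the sets $\Omega_{\rho'}$ to the sets $\Psi^{-1}(\Omega_{\rho'})$. The contraction principle, applied to $\Psi^{-1}$, gives $\mathcal U\supset\Omega_{\rho_0/4}$.

The derivative of $\mathcal F$ in $u$ is $L=L^\circ+V-f_u$, where
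$$L^\circ=(1-f_{u_{tt}})\partial_\omega^2-f_{u_{tx}}\partial_\omega\partial_x-(1+f_{u_{xx}})\partial_x^2-f_{u_t}\partial_\omega-f_{u_x}\partial_x .$$
Its principal part is that of $(1-f_{u_{tt}})X_+X_-$, where $X_\pm=\partial_\omega+v_\pm\partial_x$. The speeds $v_\pm=\pm1+O(\varepsilon)$ are holomorphic functions of the coefficients. Define

$$\partial_\pm=\partial_\omega\pm c\,\partial_x,\qquad e_\pm=X_\pm\beta_\pm+v_\pm\mp c,\qquad\kappa_\pm=1+X_\pm\alpha .$$

The equation $e_\pm=0$ says that $x\mp ct+\beta_\pm$ is constant along the corresponding characteristics. Since $\beta=\beta_\pm\pm c\alpha$, we have $v_\pm+X_\pm\beta=e_\pm\pm c\kappa_\pm$. The chain rule therefore gives

$$X_\pm(w\circ\Psi)=\kappa_\pm\,(\partial_\pm w)\circ\Psi+e_\pm\,w_x\circ\Psi.\tag{5}$$

Put $\kappa=(1-f_{u_{tt}})\kappa_+\kappa_-$, and write $g^\flat=(g/\kappa)\circ\Psi^{-1}$ for functions $g$ on $\mathcal U$. Formula (5) determines the transformed principal part, and the chain rule gives the lower-order terms:

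$$\big(L(w\circ\Psi)\big)^\flat=Mw+\mathcal Ew,\qquad M=\partial_\omega^2+c^2(-\partial_x^2+V)+b_0\partial_\omega+b_1\partial_x+b_2,\tag{6}$$

$$b_0=(L^\circ\alpha-f_{u_t})^\flat,\qquad b_1=(L^\circ\beta-f_{u_x})^\flat,\qquad b_2=(V-f_u)^\flat-c^2V.\tag{7}$$

Here $\mathcal E$ is a second-order operator with coefficients $O(|e_+|+|e_-|)$. By (G3), $|b_k|\le C\eta$ on $\Omega_\rho$.

The next lemma recovers analyticity in $x$ with an arbitrarily small loss of width.

**Lemma 4.** *Let $\varpi=\omega/c$. Suppose that $3\delta<\rho'\le\rho$ and $|\operatorname{Im}\varpi|_\infty\le\delta/\pi$. Let $g$ be bounded and holomorphic on $\Omega_{\rho'}$.*

*(i) The function*
$$J_\pm g(\theta,x)=\pm\frac1c\int_0^xg\big(\theta\mp\varpi(x-y),y\big)\,dy$$
*is holomorphic on $\Omega_{\rho'-\delta}$, is bounded by $C\sup|g|$, and satisfies $\partial_\pm J_\pm g=g$.*

*(ii) Suppose $w$ is defined for real $x\in I$, with $\|w\|_{\rho',H^2\cap H^1_0}<\infty$ and $Mw=g+r$. Then there is a holomorphic $\hat w$ on $\Omega_{\rho'-3\delta}$, vanishing at $x=0$ and $x=\pi$, with*
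$$|\hat w|\le C\big(\|w\|_{\rho',H^2}+\sup|g|\big),\qquad|M\hat w-g|\le C\delta^{-2}\|r\|_{\rho',L^2}.$$

*Proof.* (i) Let $x_*$ be the point of $I$ nearest to $x$. Integrate along $\Gamma_x=[0,x_*]\cup[x_*,x]$. The open set
$$\Omega'=\{|\operatorname{Im}\theta|_\infty+K\operatorname{dist}(x,I)+\delta x_*/\pi<\rho'\}$$
lies between $\Omega_{\rho'-\delta}$ and $\Omega_{\rho'}$.

Let $(\theta,x)\in\Omega'$ and $y\in\Gamma_x$. Then $(\theta,y)$ and $(\theta\mp\varpi(x-y),y)$ lie in $\Omega'$. On the segment $[x_*,x]$ this follows from $|\varpi|_\infty\le K$, and on $[0,x_*]$ from the bound on $\operatorname{Im}\varpi$.

For $x'$ near $x$, Cauchy's theorem lets us replace $\Gamma_{x'}$ by $\Gamma_x\cup[x,x']$. Hence $J_\pm$ acts on bounded holomorphic functions on $\Omega'$. Differentiation gives (i).

(ii) Use the set $\Omega'$ built from $\rho'-\delta$. Consider the system
$$\partial_\pm W_\pm=g-b_0\frac{W_++W_-}2-b_1\frac{W_--W_+}{2c}-(c^2V+b_2)W,\qquad W_x=\frac{W_--W_+}{2c},$$
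with $W=0$ and $W_\pm=\mp c\,w_x(\theta,0)$ at $x=0$. By (i), this is a Volterra system along the paths $\Gamma_x$. The $k$-th term of its Picard series is at most $C^k/k!$ times the size of the data. So it has a holomorphic solution bounded by $C(\|w\|_{\rho',H^2}+\sup|g|)$.

The function $\partial_\omega W-\frac12(W_++W_-)$ vanishes at $x=0$. Its $x$-derivative is $(\partial_-W_--\partial_+W_+)/2c=0$. Thus $W_\pm=\partial_\mp W$, and $MW=g$.

For real $x\in I$, the triple $(w,\partial_-w,\partial_+w)$ solves the same system with $g+r$ in place of $g$. Since $|J_\pm r|\le C\|r\|_{\rho',L^2}$ there, the Volterra estimate gives $|W-w|\le C\|r\|_{\rho',L^2}$. In particular, this bound holds for $W(\theta,\pi)$. Take $\hat w=W-\frac x\pi W(\theta,\pi)$ and apply Cauchy estimates. ∎

## 4. The first-order system

### 4.1 An algebra of matrices

We use matrices with row index $a=(\sigma,j)$ and column index $a'=(\sigma',k)$ in $\{\pm\}\times\mathbb N$, extended by zero to $\{\pm\}\times\mathbb Z$. Let $G^\sharp$ have entries $G^\sharp_{(\sigma,j),(\sigma',k)}=G_{(\sigma,j+1),(\sigma',k+1)}$. Let $\ell^2_*$ be the space with norm $\|\langle j\rangle^{1/8}z\|_{\ell^2}$. Define $\mathcal A$ by the norm
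$$\|G\|_{\mathcal A}=\|G\|_{\ell^2\to\ell^2}+\|G\|_{\ell^2_*\to\ell^2_*}+\|G^\sharp-G\|_{\ell^2\to\ell^2_*}.$$
It is a Banach algebra, because
$$(GG')^\sharp-GG'=(G^\sharp-G)G'^\sharp+G(G'^\sharp-G').$$
We call a matrix *smoothing* if it is bounded from $\ell^2$ to $\ell^2_*$. Smoothing matrices belong to $\mathcal A$. Diagonal entries of any $G\in\mathcal A$ satisfy

$$|G^\sharp_{aa}-G_{aa}|\le\langle j\rangle^{-1/8}\|G\|_{\mathcal A}.\tag{8}$$

We use the same notation for matrices without the index $\sigma$.

**Lemma 5.** *For $b\in C^2(I)$, the matrices of $b$, $b\,\partial_xD^{-1}$ and $bD^{-1}$ in the basis $(\phi_j)$ have $\mathcal A$-norm at most $C\|b\|_{C^2}$.*

*Proof.* Let $\|b\|_{C^2}=1$. First consider $G_{jk}=\int b\,\mathsf s_k\mathsf s_j$ or $G_{jk}=\int b\,\mathsf c_k\mathsf s_j$. This matrix is bounded on $\ell^2$. Its entries are fixed linear combinations of $\hat b(\pm(j-k))$ and $\hat b(\pm(j+k))$, where $\hat b(h)=\int_0^\pi be^{ihx}dx$. Integration by parts gives
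$$|\hat b(h)|\le C\langle h\rangle^{-1},\qquad|\hat b(h+2)-\hat b(h)|\le C\langle h\rangle^{-2}.$$
The second bound holds because $b(e^{2ix}-1)$ vanishes at both endpoints.

The first bound implies
$$\big|((j/k)^{1/8}-1)G_{jk}\big|\le C\,\frac{1+(j/k)^{1/8}}{j+k}.$$
The right side defines a bounded operator on $\ell^2$, by Schur's test with weight $j^{-1/2}$. So $G$ is bounded on $\ell^2_*$.

The entries of $G^\sharp-G$ are $O((j+k)^{-2})$ for $j,k\ge1$. They are $O(\langle j+k\rangle^{-1})$ on the row $j=0$ and the column $k=0$. So $G^\sharp-G$ is Hilbert–Schmidt from $\ell^2$ to $\ell^2_*$, and $G\in\mathcal A$.

Now let $(g_k,\chi_k)$ be $(\phi_k,\ \phi_k-\mathsf s_k)$ or $(\phi_k'/\lambda_k,\ \phi_k'/\lambda_k-\mathsf c_k)$. The matrix we need is
$$\int bg_k\phi_j=G_{jk}+\int b\chi_k\mathsf s_j+\int bg_k(\phi_j-\mathsf s_j).$$
By Bessel's inequality and (3), the $j$-th row of the last term has $\ell^2$ norm $O(1/j)$. So that term is smoothing.

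By (3) and the eigenvalue equation, $|\chi_k|\le C/k$ and $|\chi_k'|\le C$. Hence the $k$-th column of the middle term has $\ell^2$ norm $O(1/k)$ and entries $O(1/j)$. Splitting the sum at $j=k^2$ gives
$$\sum_jj^{1/4}\Big|\int b\chi_k\mathsf s_j\Big|^2\le Ck^{-3/2}.$$
This is summable in $k$, so the middle term is smoothing too. Finally, $D^{-1}$ is smoothing, which handles $bD^{-1}$. ∎

### 4.2 The system and its normal form

With $z^\pm=\partial_\omega w\pm icDw$, the equation $Mw=g$ becomes $\mathcal Lz=(g,g)$, where
$$(\mathcal Lz)^\pm=\partial_\omega z^\pm\mp icDz^\pm+b_0\frac{z^++z^-}2+(b_1\partial_x+b_2)\frac{D^{-1}(z^+-z^-)}{2ic}.$$
Conversely, suppose that $\mathcal Lz=(g+r^+,g+r^-)$, and put $w=(2icD)^{-1}(z^+-z^-)$. Subtracting and adding the two equations gives

$$Mw=g+\frac{r^++r^-}2+(\partial_\omega+b_0)\frac{D^{-1}(r^+-r^-)}{2ic}.\tag{9}$$

Let $T(\theta)$ multiply the component $(\sigma,j)$ by $e^{i\sigma\theta_j}$ if $j\in S$, and by $1$ otherwise.

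Partition the indices into *blocks*. There is one tangential block $\mathsf t=\{\pm\}\times S$, and each $(\sigma,j)$ with $j\notin S$ forms a normal block. For a normal block $A=\{(\sigma,j)\}$ put $d_A=\sigma\lambda_j$ and $h_A=\sigma j$. Put $d_{\mathsf t}=h_{\mathsf t}=0$. Let $\Lambda$ be the diagonal matrix equal to $d_A$ on each block $A$. Then

$$T^{-1}\mathcal LT=\partial_\omega-ic\Lambda+Q .$$

The matrix $Q$ consists of the terms containing $b_0,b_1,b_2$, conjugated by $T$, and of the diagonal entries $i\sigma(\omega_j-c\lambda_j)$ for $j\in S$. By Lemma 5 and (4),
$$\|Q\|_{\rho-\delta,\mathcal A}\le C\delta^{-\nu-2}\eta .$$

Define the derivation $\nabla G=\partial_\omega G-ic[\Lambda,G]$ entrywise. We seek $\Phi(\theta)$ close to the identity, and a constant block-diagonal $Z=\operatorname{diag}(Z_A)$, for which
$$R=\nabla\Phi+Q\Phi-\Phi Z$$
vanishes. In any case,

$$\mathcal L\,T\Phi=T(\Phi\mathcal N+R),\qquad\mathcal N=\partial_\omega-ic\Lambda+Z.\tag{10}$$

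### 4.3 Small divisors

Assume $\|Z\|_{\mathcal A}\le\eta$. On matrices $Y$ with rows in $A$ and columns in $A'$, define
$$H_{\ell AA'}Y=i\big(\omega\cdot\ell-c(d_A-d_{A'})\big)Y+Z_AY-YZ_{A'}.$$
This operator acts on a space of dimension at most $4\nu^2$.

We also allow $A'$ to be a dummy block $o$ of size one, with $d_o=h_o=Z_o=0$. Then $H_{\ell Ao}$ is the restriction of $\mathcal N$ to the Fourier mode $\ell$ and the block $A$. We call $(\ell,A,A')$ *admissible* unless it equals $(0,A,A)$ or $(0,\mathsf t,o)$.

Exponents $\tau>\tau_1>0$ will be fixed in Section 6. The data are *$N$-nonresonant* if $|\operatorname{Im}(\omega/c)|_\infty\le1/N$ and, for all $|\ell|\le N$,

$$|\omega\cdot\ell-ch|\ge N^{-\tau_1}\qquad\text{for }h\in\mathbb Z,\ (\ell,h)\ne0,\tag{11}$$

$$|\det H_{\ell AA'}|\ge N^{-\tau}\qquad\text{for admissible }(\ell,A,A').\tag{12}$$

By (3), $H_{\ell AA'}=i(\omega\cdot\ell-c(h_A-h_{A'}))+O(1)$. So there is a constant $C_0$ such that (11) and (12) hold automatically, with right side $1$, when $|h|$ or $|h_A-h_{A'}|$ exceeds $C_0N$. A Neumann series in that range, and Cramer's rule outside it, give

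$$\|H_{\ell AA'}^{-1}\|\le N^C\langle h_A-h_{A'}\rangle^{-1}\tag{13}$$

for nonresonant data and admissible triples with $|\ell|\le N$.

Let $G^{\rm d}$ be the block-diagonal part of the $\theta$-average of $G$. By (8), $\|G^{\rm d}\|_{\mathcal A}\le C\|G\|_{0,\mathcal A}$.

**Lemma 6.** *For $N$-nonresonant data, the equation*
$$\nabla Y+[Z,Y]=G^{\rm d}-\Pi_NG$$
*has a unique solution with $Y=\Pi_NY$ and $Y^{\rm d}=0$. It satisfies $\|Y\|_{\rho',\mathcal A}\le N^C\|G\|_{\rho',\mathcal A}$.*

*Proof.* Fix a Fourier mode $\ell$ and drop it from the notation. On admissible blocks $Y_{AA'}=-H_{AA'}^{-1}G_{AA'}$, and the other blocks vanish.

By (13) and Cauchy–Schwarz, the absolute sum of each row and each column of $Y$ is at most $N^C\|G\|_{\ell^2\to\ell^2}$. Schur's test then bounds $Y$ on $\ell^2$; this argument is from [23]. Conjugating by the weights gives the bound on $\ell^2_*$.

It remains to bound $Y^\sharp-Y$. Finitely many rows and columns of a matrix bounded on both spaces form a smoothing matrix. So we may assume $j,k>\max S$. There $H$ is scalar, and entrywise
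$$Y^\sharp-Y=-\frac{G^\sharp-G}{H^\sharp}+G\,\frac{H^\sharp-H}{HH^\sharp}.$$
On the excluded diagonal entries, $Y^\sharp=Y=0$.

If $\sigma=\sigma'$, then (3) and (8) give $|H^\sharp-H|\le C(j^{-1/8}+k^{-1/8})$. If $\sigma\ne\sigma'$, then $|H^\sharp-H|\le C$. In both cases
$$|H^\sharp-H|\le Cj^{-1/8}\langle\sigma j-\sigma'k\rangle .$$
Using (13), we obtain
$$j^{1/8}|(Y^\sharp-Y)_{aa'}|\le N^C\,\frac{j^{1/8}|(G^\sharp-G)_{aa'}|+|G_{aa'}|}{\langle j-k\rangle}.$$
The same row and column argument finishes the proof. ∎

## 5. The Newton step

A *state of width $\rho$* is a tuple
$$\mathfrak S=(u,\omega,\zeta;\ \beta_\pm,c;\ \Phi,Z)$$
satisfying (G1)–(G3), with $Z$ constant and block diagonal, and with $|\zeta|$, $\|\Phi-\mathrm{Id}\|_{\rho,\mathcal A}$ and $\|Z\|_{\mathcal A}$ at most $\eta$. The distance between two states is measured in these same norms, on the smaller domain. The *error* of a state is
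$$\max\Big\{\sup_{\mathcal U}|\mathcal F|,\ \sup_{\mathcal U}|e_\pm|,\ \|R\|_{\rho,\mathcal A}\Big\}.$$

Define two involutions on vector functions of real $\theta$:
$$(\mathcal Cz)_{\sigma,j}(\theta)=\overline{z_{-\sigma,j}(\theta)},\qquad(\mathcal Sz)_{\sigma,j}(\theta)=z_{-\sigma,j}(-\theta).$$

For real $p$, a state is *real* if $\omega,\zeta,c$ are real, $u$ and $\beta_\pm$ are real at real points, and $\Phi$ and $Z$ commute with $\mathcal C$.

Under (R), a state is *reversible* if $u$ is even in $\theta$, $\zeta=0$, $\beta_-(\theta,x)=\beta_+(-\theta,x)$, $\Phi$ commutes with $\mathcal S$, and $Z$ anticommutes with $\mathcal S$.

Set
$$\varepsilon_0=\varepsilon^{3/4},\qquad\varepsilon_{n+1}=\varepsilon_n^{3/2},\qquad N_n=(\log\varepsilon_n)^2,\qquad\rho_{n+1}=\rho_n-N_n^{-1/4}.$$
Then $N_n=(9/4)^nN_0$. For small $\varepsilon$ we have $\rho_n\ge\rho_0/2$ and $\sum\varepsilon_n^{3/4}\le\eta/2$.

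The initial state is $\mathfrak S_0=(u^0,\omega^0,0;\,0,1;\,\mathrm{Id},0)$, of width $\rho_0$. Its error is $O(\varepsilon)\le\varepsilon_0$, because its $\mathcal F$, $e_\pm$ and $b_k$ are $O(\varepsilon)$ on $\Omega_{2\rho_0}$.

**Proposition 7.** *Let $\varepsilon$ be small, depending also on $\tau_1,\tau$. Let $\mathfrak S$ be an $N_n$-nonresonant state of width $\rho_n$ and error at most $\varepsilon_n$, within distance $\eta/2$ of $\mathfrak S_0$. Then there is a state $\tilde{\mathfrak S}$ of width $\rho_{n+1}$ and error at most $\varepsilon_{n+1}$, within distance $\varepsilon_n^{3/4}$ of $\mathfrak S$. The construction preserves holomorphic dependence on $p$, reality and reversibility.*

*Proof.* Write $N=N_n$ and $\delta=N^{-1/3}$. Then $e^{-\delta N}\le\varepsilon_n$, and Lemma 4 applies.

We write $g\prec t$ if the norm of $g$ is at most $N^Ct$. The norm is the supremum on $\Omega_{\rho'}$ or $\Psi^{-1}(\Omega_{\rho'})$, or $\|\cdot\|_{\rho'}$, as appropriate, where $\rho'$ is the current width. Each use of a Cauchy estimate, of (4), or of Lemma 4 lowers $\rho'$ by at most $3\delta$. The number of such uses is bounded, so the total loss is less than $N^{-1/4}$.

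**Step 1: correcting the solution.** For $y=(\hat\omega,\hat\zeta)$, let $Py$ be the derivative of $\mathcal F$ with respect to $(\omega,\zeta)$ in the direction $y$. By (G3),
$$Py=-\sum_{j\in S}\big(2\lambda_j\xi_j\hat\omega_j\cos\theta_j+\hat\zeta_j\sin\theta_j\big)\phi_j+O(\eta|y|).$$

For a function $g$ on $\mathcal U$, put $\mathcal Ig=\Phi^{-1}T^{-1}(g^\flat,g^\flat)$, with $x$ restricted to $I$. Let $\pi_0$ take the $\theta$-average of the components in the block $\mathsf t$. Then
$$(\pi_0\mathcal IPy)_{\sigma,j}=-\lambda_j\xi_j\hat\omega_j+\tfrac{i\sigma}2\hat\zeta_j+O(\eta|y|).$$
So $\pi_0\mathcal IP$ has a uniformly bounded inverse on $\mathbb C^{2\nu}$. Choose the unique $y$ for which $g=-\mathcal F-Py$ satisfies $\pi_0\mathcal Ig=0$. Then $y,g\prec\varepsilon_n$.

By (13), there is a unique $q=\Pi_Nq$ with $\pi_0q=0$ and $\mathcal Nq=\Pi_N\mathcal Ig$. It satisfies $q\prec\varepsilon_n$ in $\ell^2$. By (10), $z=T\Phi q$ solves
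$$\mathcal Lz=(g^\flat,g^\flat)+T\big(Rq-\Phi\Pi_N^\perp\mathcal Ig\big),$$
and the last term is $\prec\varepsilon_n^2$.

Put $w=(2icD)^{-1}(z^+-z^-)$. By (9), $Mw=g^\flat+r$ with $r\prec\varepsilon_n^2$ in $L^2$. Read coefficientwise, this equation gives $D^2w\prec\varepsilon_n$. Hence $w\prec\varepsilon_n$ in $H^2\cap H^1_0$.

Lemma 4(ii) now provides a holomorphic $\hat w\prec\varepsilon_n$, vanishing at both ends, with $M\hat w-g^\flat\prec\varepsilon_n^2$. Put $\hat u=\hat w\circ\Psi$, which also vanishes at both ends. Since $\mathcal E\hat w\prec\varepsilon_n^2$, formula (6) gives
$$\mathcal F+L\hat u+Py\prec\varepsilon_n^2 .$$
Set $(\tilde u,\tilde\omega,\tilde\zeta)=(u+\hat u,\omega+\hat\omega,\zeta+\hat\zeta)$. By Taylor's formula, $\mathcal F(\tilde u,\tilde\omega,\tilde\zeta)\prec\varepsilon_n^2$.

**Step 2: correcting the coordinates.** Let $\tilde X_\pm$ and $\tilde v_\pm$ be computed from $(\tilde u,\tilde\omega)$. The coefficients of $\tilde X_\pm-X_\pm$ are $\prec\varepsilon_n$. Hence
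$$e'_\pm=\tilde X_\pm\beta_\pm+\tilde v_\pm\mp c\prec\varepsilon_n .$$
For a constant $\hat c$, put
$$g_\pm=\frac{\pm\hat c-e'_\pm}{\kappa_\pm}\circ\Psi^{-1},\qquad B(\theta)=(J_+g_++J_-g_-)(\theta,\pi).$$
The average of $B$ is affine in $\hat c$, with slope $2\pi+O(\eta)$. Choose $\hat c$ so that this average is zero. Then $\hat c,B\prec\varepsilon_n$. Define
$$\vartheta(\theta)=\sum_{0<|\ell|\le N}\frac{B_\ell\,e^{i\ell\cdot\theta}}{2i\sin(\pi\varpi\cdot\ell)},\qquad\gamma_\pm=J_\pm g_\pm\pm\vartheta(\theta\mp\varpi x)-\frac x{2\pi}\Pi_N^\perp B .$$

We have $|\sin\pi z|\ge2\operatorname{dist}(z,\mathbb Z)$ for complex $z$. So (11) gives $\vartheta\prec\varepsilon_n$. Also $|\operatorname{Im}(\varpi x)|_\infty\le\delta+K\operatorname{dist}(x,I)$. Therefore
$$\gamma_\pm\prec\varepsilon_n,\qquad\partial_\pm\gamma_\pm-g_\pm\prec\varepsilon_n^2 .$$
Since $\vartheta(\theta+\pi\varpi)-\vartheta(\theta-\pi\varpi)=\Pi_NB$, the sum $\gamma_++\gamma_-$ vanishes at $x=\pi$. It also vanishes at $x=0$.

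Set $\tilde\beta_\pm=\beta_\pm+\gamma_\pm\circ\Psi$ and $\tilde c=c+\hat c$. Then (G1) holds, and (5) gives
$$\tilde e_\pm=e'_\pm\mp\hat c+\tilde X_\pm(\gamma_\pm\circ\Psi)\prec\varepsilon_n^2 .$$

The new map satisfies $\tilde\Psi\circ\Psi^{-1}-\mathrm{id}\prec\varepsilon_n$ in $C^1(\Omega_{\rho'})$. By convexity, $\tilde\Psi\circ\Psi^{-1}$ is injective there. By the contraction principle, its image contains $\Omega_{\rho'-\delta}$. So (G2) holds with $\tilde{\mathcal U}=\tilde\Psi^{-1}(\Omega_{\rho_{n+1}})\subset\mathcal U$.

**Step 3: correcting the normal form.** Formulas (7) and Cauchy estimates give $\tilde b_k-b_k\prec\varepsilon_n$. By Lemma 5, $\tilde Q-Q\prec\varepsilon_n$ in $\mathcal A$. Moreover,

$$\tilde\nabla-\nabla=\frac{\hat c}c\,\nabla+\Big(\hat\omega-\frac{\hat c}c\,\omega\Big)\cdot\partial_\theta.\tag{14}$$

Since $\nabla\Phi=R-Q\Phi+\Phi Z\prec1$, it follows that
$$R'=\tilde\nabla\Phi+\tilde Q\Phi-\Phi Z\prec\varepsilon_n .$$

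Apply Lemma 6, with the old data, to $G=\Phi^{-1}R'$. Then $Y\prec\varepsilon_n$, and the equation for $Y$ gives $\nabla Y\prec\varepsilon_n$. Set $\tilde\Phi=\Phi(\mathrm{Id}+Y)$ and $\tilde Z=Z+G^{\rm d}$. The product rule gives
$$\begin{aligned}\tilde R&=R'(\mathrm{Id}+Y)+\Phi\big(\tilde\nabla Y+[Z,Y]-G^{\rm d}-YG^{\rm d}\big)\\&=R'Y+\Phi\big(\Pi_N^\perp G+(\tilde\nabla-\nabla)Y-YG^{\rm d}\big).\end{aligned}$$
By (4) and (14), $\tilde R\prec\varepsilon_n^2$.

All increments are thus at most $N^C\varepsilon_n$, and all new errors are at most $N^C\varepsilon_n^2$. For small $\varepsilon$ we have $N_n^C\le\varepsilon_n^{-1/4}$ for every $n$. This proves the stated bounds.

**Symmetries.** Every object above is given by an explicit formula or as the unique solution of a linear problem. Each therefore depends holomorphically on $p$ and respects complex conjugation.

Now suppose the state is reversible. Then $v_-(\theta,x)=-v_+(-\theta,x)$, $\alpha$ is odd in $\theta$, and $\beta$ is even. So $\Psi$ commutes with $\theta\mapsto-\theta$, $b_0$ is odd, and $b_1,b_2$ are even. Consequently $T$ commutes with $\mathcal S$, while $\partial_\omega$, $\Lambda$, $Q$ and $\mathcal N$ anticommute with it.

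In Step 1, $(\hat\omega,-\hat\zeta)$ solves the same equation as $(\hat\omega,\hat\zeta)$, so $\hat\zeta=0$. Then $\mathcal Sq=-q$, so $w$, $\hat w$ and $\hat u$ are even.

In Step 2, $g_-(\theta,x)=-g_+(-\theta,x)$. Hence $B$ is even, $\vartheta$ is odd, and $\gamma_-(\theta,x)=\gamma_+(-\theta,x)$.

In Step 3, $G$ and $G^{\rm d}$ anticommute with $\mathcal S$. By uniqueness, $Y$ commutes with $\mathcal S$. ∎

## 6. Iteration and measure estimates

Let $\mathcal K$ be the family of the following functions on $\mathcal P$:
$$\frac{\omega^0\cdot\ell-h}{1+|\ell|+|h|}\quad\big((\ell,h)\neq0\big),\qquad\frac{\omega^0\cdot\ell-d_A+d_{A'}}{1+|\ell|+|h_A-h_{A'}|}\quad\big((\ell,A,A')\text{ admissible}\big).$$

**Lemma 8.** *There are an integer $s\ge1$ and constants $C,\eta_0>0$ with the following property. If $g\in\mathcal K$, $1\le k\le4\nu^2$, and $G:\mathcal P\to\mathbb C$ satisfies $\|G-g^k\|_{C^s}\le\eta_0$, then*
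$$\operatorname{meas}\{p\in\mathcal P:|G(p)|<t\}\le Ct^{1/s}\qquad(0<t<1).$$

*Proof.* The family is uniformly bounded on $\mathcal P_{\mathbb C}$. So its closure $\overline{\mathcal K}$ in $C^\infty(\mathcal P)$ is compact and consists of analytic functions.

We claim that $0\notin\overline{\mathcal K}$. Take a convergent sequence in $\mathcal K$. After passing to a subsequence, one of three cases occurs.

1. The indices are constant. The function is then a nontrivial linear combination of $1$ and the $\lambda_j$.
2. The denominators tend to infinity. Since $d_A-h_A$ is bounded, the limit is $\omega^0\cdot l-l'$ with $|l|+|l'|=1$.
3. The indices $\ell$ and $h=h_A-h_{A'}$ are constant, and $|h_A|\to\infty$. Admissibility gives $(\ell,h)\ne0$. By (3), the limit is a nonzero multiple of $\omega^0\cdot\ell-h$.

In each case the limit is nonzero, by the independence hypothesis and analyticity on the connected set $\mathcal M$.

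Thus, for each $g\in\overline{\mathcal K}$, each $k$ and each $p$, some directional derivative $\partial_e^j(g^k)(p)$ with $j\geq0$ is nonzero. By compactness, finitely many choices of an order $j\le s$, a direction $e$ and a ball suffice, with a common lower bound $2\eta_0$. On the relevant balls, $|\partial_e^j\operatorname{Re}G|\ge\eta_0$.

If $j=0$, the sublevel set in that ball is empty for $t<\eta_0$. If $j\ge1$, we use the classical estimate that $|F^{(j)}|\ge\eta_0$ on an interval implies $\operatorname{meas}\{|F|<t\}\le C_j(t/\eta_0)^{1/j}$; see [9]. Apply it on lines parallel to $e$ and use Fubini's theorem. ∎

Now fix
$$\tau_1=s(\nu+2),\qquad\tau=s(\nu+8\tau_1+18),\qquad r_n=N_n^{-\tau-4\nu^2-1}.$$
Let $r_{-1}$ be a small fixed constant.

**The iteration.** We construct compact sets $\mathcal P=\mathcal P_0\supset\mathcal P_1\supset\cdots$ and states $\mathfrak S_n$ of width $\rho_n$ and error at most $\varepsilon_n$. The state $\mathfrak S_n$ will be holomorphic in $p$ on the complex $r_{n-1}$-neighbourhood of $\mathcal P_n$. It will be real for real $p$, and reversible under (R).

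Given $\mathfrak S_n$, let $\mathcal P_{n+1}$ be the set of $p\in\mathcal P_n$ at which (11) and (12) hold for $N=N_n$, with the right sides doubled.

Cauchy estimates on the increments show that $\omega_n$, $c_n$ and $Z_n$ have uniformly bounded $p$-derivatives within distance $r_{n-1}/2$ of $\mathcal P_n$. Hence the divisors in (11) and (12) that are not automatically large have derivatives $O(N_n^{4\nu^2})$. Also $\omega_n/c_n$ is real on $\mathcal P_n$. So $\mathfrak S_n$ is $N_n$-nonresonant on the complex $r_n$-neighbourhood of $\mathcal P_{n+1}$. Proposition 7 defines $\mathfrak S_{n+1}$ there.

**Smooth extensions.** Let $F_n$ denote $\omega_n$, $c_n$, an entry of $Z_n$, or the coefficient of $e^{i\theta_j}\phi_j$ in $u_n$ for some $j\in S$. Choose smooth cutoffs $\chi_k$ equal to one on $\mathcal P_{k+1}$, supported within $r_k/2$ of that set, with $\|\chi_k\|_{C^s}\le Cr_k^{-s}$. The function
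$$F_n^{\rm ext}=F_0+\sum_{k<n}\chi_k(F_{k+1}-F_k)$$
agrees with $F_n$ on $\mathcal P_n$. For all $n\le\infty$,

$$\|F_n^{\rm ext}-F_0\|_{C^s(\mathcal P)}\le C\sum_kr_k^{-s}\varepsilon_k^{3/4}\le\eta.\tag{15}$$

**Lemma 9.** *The set $\mathcal P_\infty=\bigcap\mathcal P_n$ satisfies $\operatorname{meas}(\mathcal P\setminus\mathcal P_\infty)\le C/(\log\varepsilon)^2$.*

*Proof.* Let $N=N_n$. Form the divisors with the extended functions. By (15),
$$\frac{H_{\ell AA'}}{i(1+|\ell|+|h_A-h_{A'}|)}=g\cdot\mathrm{Id}+O_{C^s}(\eta)\qquad\text{for some }g\in\mathcal K .$$
Its determinant is $g^k+O_{C^s}(\eta)$ with $k\le4\nu^2$. The denominator has modulus at least one. So by Lemma 8, each doubled condition (12) excludes measure $O(N^{-\tau/s})$. In the same way, each doubled condition (11) excludes measure $O(N^{-\tau_1/s})$.

There are $O(N^{\nu+1})$ conditions (11) that are not automatic. Together they exclude measure $O(1/N)$.

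For (12), we may assume $|h_A-h_{A'}|\le C_0N$. Suppose that $|h_A|\ge N^{8(\tau_1+2)}$. Then both blocks are normal and have the same sign. By (3) and (8), on $\mathcal P_n$,
$$H_{\ell AA'}=i\big(\omega_n\cdot\ell-c_n(h_A-h_{A'})\big)+O(N^{-\tau_1-1}).$$
These conditions therefore follow from the doubled conditions (11).

There remain $O(N^{\nu+8\tau_1+17})$ conditions, which exclude measure $O(1/N)$. Finally, $\sum N_n^{-1}\le C/(\log\varepsilon)^2$. ∎

## 7. Proof of Theorem 1

### 7.1 Existence

For $p\in\mathcal P_\infty$ the states converge. The limit $u$ is real and holomorphic on $\Omega_{\rho_0/4}$, and $\mathcal F=0$, $e_\pm=0$, $R=0$. The doubled condition (11) with $h=0$ gives $|\omega\cdot\ell|\ge N_n^{-\tau_1}$ for $0<|\ell|\le N_n$. So $\omega$ is Diophantine.

Under (R), $\zeta_n=0$ for every $n$. Under (L), the action on $\mathbb T^S\times I$ is invariant under translations of $\theta$, and $\partial_{\theta_j}u_n$ vanishes at both ends. Hence $\int\mathcal F(u_n,\omega_n,0)\,\partial_{\theta_j}u_n=0$. Integration by parts gives
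$$\int\mathcal F(u_n,\omega_n,\zeta_n)\,\partial_{\theta_j}u_n=(\zeta_n)_j\int u_n\cos\theta_j\,\phi_j .$$
The last integral is $(2\pi)^\nu\xi_j/2+O(\eta)$. In both cases, therefore,

$$|\zeta_n|\le C\varepsilon_n\quad\text{at all complex }p\text{ where }\mathfrak S_n\text{ is defined}.\tag{16}$$

Thus $\zeta=0$, and $U=\varepsilon u$ satisfies (a).

### 7.2 Linear stability

Fix $p\in\mathcal P_\infty$ and $\theta$. Evaluate all coefficients at $\theta+\omega t$, so that $\partial_\omega$ becomes $\partial_t$. The map $(t,x)\mapsto(t+\alpha,x+\beta)$ is a diffeomorphism of $\mathbb R\times I$, and is $O(\eta)$-close to the identity in $C^2$. By (6), it transforms the linearized equation $L\psi=0$ into $Mw=0$.

For either equation, the standard energy estimate shows that the energy norm at time $t$ is comparable to the $H^1$ norm on $[t-k,t+k]\times I$, for $k=1,2$, uniformly in $t$. Hence $\|\psi(t)\|_{\rm en}\asymp\|w(t)\|_{\rm en}$.

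By (10), the substitution $(w_t\pm icDw)_\pm=T\Phi q$ gives the constant-coefficient system

$$\dot q=(ic\Lambda-Z)q,\qquad\|q(t)\|_{\ell^2}\asymp\|\psi(t)\|_{\rm en}.\tag{17}$$

**Normal directions.** Let $A=\{(\sigma,j)\}$ be a normal block. We show that $Z_A$ is purely imaginary. Under (R), reality and reversibility give $\overline{Z_{(\sigma,j)}}=Z_{(-\sigma,j)}=-Z_{(\sigma,j)}$.

Under (L), the operator $L$ is formally symmetric. Hence so is $\varrho M$, where $\varrho=1+O(\eta)$ is $\kappa$ divided by the Jacobian of the change of variables, written in the new coordinates. A real symmetric operator with this principal part has the form
$$\varrho M=\partial_t\varrho\,\partial_t-c^2\partial_x\varrho\,\partial_x+\text{a real potential}.$$
So $\operatorname{Im}\int\varrho\,w_t\bar w\,dx$ is conserved for complex solutions.

Take the solution of (17) whose initial value is the basis vector of $A$. Put $\chi(t)=e^{(icd_A-Z_A)t}$. Then
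$$w_t=\chi(t)\Big(\frac{\phi_j}2+O_{L^2}(\eta)\Big),\qquad w=\frac{\chi(t)}{\lambda_j}\Big(\frac{\sigma\phi_j}{2ic}+O_{L^2}(\eta)\Big),$$
uniformly in $j$ and $t$. The first formula follows from $\Phi-\mathrm{Id}=O(\eta)$. For the second, note that $R=0$ gives $[\Lambda,\Phi]=O(\eta)$ on $\ell^2$, and that $\lambda_j/\lambda_k\le C(1+|d_A-d_{A'}|)$ whenever $(\sigma',k)\in A'$.

The conserved quantity therefore equals
$$e^{-2t\operatorname{Re}Z_A}\,\frac{\sigma+O(\eta)}{4c\lambda_j},$$
which forces $\operatorname{Re}Z_A=0$. In both cases, solutions of (17) with $q_{\mathsf t}=0$ have constant norm.

**Tangential directions.** The functions $\psi_j=(\partial_{\theta_j}u)(\theta+\omega t,x)$, for $j\in S$, are bounded solutions of $L\psi=0$.

Cauchy estimates on balls of radius $r_{n-1}$ show that $\partial_{\xi_j}u_n$ and $\partial_{\xi_j}\omega_n$ converge at $p$. Their limits $u^{(j)}$ and $\omega^{(j)}$ are $O(\eta)$-close to $\cos\theta_j\,\phi_j$ and $0$. By (16), the $\xi_j$-derivative of $\mathcal F(u_n,\omega_n,0)$ tends to zero.

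Differentiate in $\xi_j$ the approximate equation satisfied by $u_n(\theta+\omega_nt,x)$, and pass to the limit. This shows that
$$\psi^{(j)}=\big(u^{(j)}+t\,\omega^{(j)}\cdot\partial_\theta u\big)(\theta+\omega t,x)$$
solves $L\psi=0$. It grows at most linearly.

Up to $O(\eta)$, the vectors $q_{\mathsf t}(0)$ of $\psi_j$ and $\psi^{(j)}$ are supported on the indices $(\pm,j)$. Their components there are $-\xi_j\lambda_j(1,1)$ and $i\lambda_j(1,-1)$. These $2\nu$ vectors thus form a basis of $\mathbb C^{2\nu}$.

Every solution is therefore a linear combination of the $\psi_j$ and $\psi^{(j)}$, plus a solution with $q_{\mathsf t}=0$. The coefficients are bounded by $C\|\psi(0)\|_{\rm en}$. This proves (c).

### 7.3 Density of amplitudes

Let $\mathsf a_j(p)/2$ be the coefficient of $e^{i\theta_j}\phi_j$ in $u$. Then $\mathsf a_j=\xi_j+O(\eta)$. A translation of $\theta$ by $O(\eta)$ makes all these coefficients positive. Put $\mathbf a=\varepsilon(|\mathsf a_j|)_{j\in S}$. The two errors in (b) are $O(\varepsilon^{1/2})$ and $O(\varepsilon^{3/2})$, while $|\mathbf a|\ge\xi_*\varepsilon/2$. So $\mathbf a$ is persistent when $\varepsilon$ is small.

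Take $\varepsilon=2^{-k}$. The bounds of Lemma 9 are summable in $k$. By Fubini's theorem, for almost every $\mu\in\mathcal M_0$, the measure of the compact slice $\{\xi:(\mu,\xi)\in\mathcal P_\infty\}$ tends to $(1-\xi_*)^\nu$.

By (15), the map $\xi\mapsto(|\mathsf a_j|)_j$ extends to a map on $[\xi_*,1]^S$ that is $O(\eta)$-close to the identity in $C^1$. It is therefore injective, with Jacobian $1+O(\eta)$. So a compact set of persistent amplitudes fills a proportion $(1-\xi_*)^\nu-o(1)$ of $(0,2^{-k}]^S$.

Now use countably many cubes $\mathcal M_0$ covering $\mathcal M$, all finite sets $S$, and a sequence $\xi_*\to0$. For almost every $\mu$, the union $\mathcal G$ of these compact sets has density one along dyadic scales. At intermediate scales, the proportion occupied by its complement is at most $2^\nu$ times that at the next larger dyadic scale. This proves Theorem 1. ∎

## 8. Proofs of the corollaries

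**Corollary 2.** Here $\lambda_j(m)=\sqrt{E_j+m}$, where $E_1<E_2<\cdots$ are the Dirichlet eigenvalues of $-\partial_x^2+V_0$. Suppose a finite linear combination of $1$ and the $\lambda_j$ vanishes. Let $j$ be the least index with a nonzero coefficient. The relation extends analytically to $m>-E_j$. As $m\downarrow-E_j$, exactly one term has an unbounded derivative, which is a contradiction. So Theorem 1 applies. ∎

**Corollary 3.** Let $\mathcal M$ be the open convex cone of positive functions in $\mathcal V$. Make the Liouville change of variables
$$T_0=\frac1\pi\int_0^1\frac{dX}{c_0},\qquad x=\frac1{T_0}\int_0^X\frac{dX'}{c_0},\qquad t'=\frac t{T_0},\qquad u=c_0^{-1/2}w .$$
It turns (2) into (1), with
$$V=c_0^{1/2}\,\partial_x^2\big(c_0^{-1/2}\big)$$
and a nonlinearity $f(x,u,u_x,u_{xx};c_0)$. Both are jointly analytic, and (R) holds. The eigenvalues are positive because those of $-c_0^2\partial_X^2$ are.

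If $c_0$ is affine in $X$, then it is exponential in $x$. In that case $V$ is the constant
$$m=\Big(\frac1{2\pi}\log\frac{c_0(1)}{c_0(0)}\Big)^2,$$
which takes every positive value. On this subfamily $\lambda_j=\sqrt{j^2+m}$. By the preceding proof, the functions $1,\lambda_1,\lambda_2,\dots$ are independent on the subfamily, and hence on $\mathcal M$. So Theorem 1 applies. ∎

## References

1. T. Alazard, C. Shao, *Paracomposition operators and paradifferential reducibility*, arXiv:2410.17211.
2. P. Baldi, *Periodic solutions of forced Kirchhoff equations*, Ann. Sc. Norm. Super. Pisa 8 (2009).
3. P. Baldi, M. Berti, E. Haus, R. Montalto, *Time quasi-periodic gravity water waves in finite depth*, Invent. Math. 214 (2018).
4. P. Baldi, M. Berti, R. Montalto, *KAM for autonomous quasi-linear perturbations of KdV*, Ann. Inst. H. Poincaré C 33 (2016).
5. D. Bambusi, M. Berti, E. Magistrelli, *Degenerate KAM theory for partial differential equations*, J. Differential Equations 250 (2011).
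6. M. Berti, L. Biasco, M. Procesi, *KAM theory for the Hamiltonian derivative wave equation*, Ann. Sci. Éc. Norm. Supér. 46 (2013); *KAM for reversible derivative wave equations*, Arch. Ration. Mech. Anal. 212 (2014).
7. M. Berti, R. Feola, M. Procesi, S. Terracina, *Reducibility of Klein–Gordon equations with maximal order perturbations*, arXiv preprint (February 2024).
8. J. Bourgain, *Construction of quasi-periodic solutions for Hamiltonian perturbations of linear equations and applications to nonlinear PDE*, Int. Math. Res. Not. (1994).
9. A. Carbery, M. Christ, J. Wright, *Multidimensional van der Corput and sublevel set estimates*, J. Amer. Math. Soc. 12 (1999).
10. L. Chierchia, J. You, *KAM tori for 1D nonlinear wave equations with periodic boundary conditions*, Comm. Math. Phys. 211 (2000).
11. J.-M. Delort, *A quasi-linear Birkhoff normal forms method. Application to the quasi-linear Klein–Gordon equation on $S^1$*, Astérisque 341 (2012).
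12. L. H. Eliasson, *Discrete one-dimensional quasi-periodic Schrödinger operators with pure point spectrum*, Acta Math. 179 (1997).
13. L. H. Eliasson, S. Kuksin, *KAM for the nonlinear Schrödinger equation*, Ann. of Math. 172 (2010).
14. R. Feola, F. Giuliani, R. Montalto, M. Procesi, *Reducibility of first order linear operators on tori via Moser's theorem*, J. Funct. Anal. 276 (2019).
15. R. Feola, F. Giuliani, M. Procesi, *Reducible KAM tori for the Degasperis–Procesi equation*, Comm. Math. Phys. 377 (2020).
16. T. Kato, *Perturbation Theory for Linear Operators*, Springer (1966).
17. G. Iooss, P. Plotnikov, J. Toland, *Standing waves on an infinitely deep perfect fluid under gravity*, Arch. Ration. Mech. Anal. 177 (2005).
18. S. Kuksin, *Hamiltonian perturbations of infinite-dimensional linear systems with an imaginary spectrum*, Funct. Anal. Appl. 21 (1987).
19. P. Lax, *Development of singularities of solutions of nonlinear hyperbolic partial differential equations*, J. Math. Phys. 5 (1964).
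20. H. Lewy, *Über das Anfangswertproblem einer hyperbolischen nichtlinearen partiellen Differentialgleichung zweiter Ordnung mit zwei unabhängigen Veränderlichen*, Math. Ann. 98 (1928).
21. R. Montalto, *Quasi-periodic solutions of forced Kirchhoff equation*, NoDEA 24 (2017).
22. J. Moser, *Convergent series expansions for quasi-periodic motions*, Math. Ann. 169 (1967).
23. J. Pöschel, *A KAM-theorem for some nonlinear partial differential equations*, Ann. Sc. Norm. Super. Pisa 23 (1996); *Quasi-periodic solutions for a nonlinear wave equation*, Comment. Math. Helv. 71 (1996).
24. P. Rabinowitz, *Periodic solutions of nonlinear hyperbolic partial differential equations II*, Comm. Pure Appl. Math. 22 (1969).
25. H. Rüssmann, *Invariant tori in non-degenerate nearly integrable Hamiltonian systems*, Regul. Chaotic Dyn. 6 (2001).
26. B. Temple, R. Young, *The nonlinear theory of sound*, arXiv:2305.15623.
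27. C. E. Wayne, *Periodic and quasi-periodic solutions of nonlinear wave equations via KAM theory*, Comm. Math. Phys. 127 (1990).
28. J. You, *Perturbations of lower dimensional tori for Hamiltonian systems*, J. Differential Equations 152 (1999).
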